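\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\nnpar}[1]{\vskip 10pt\noindent{\scshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

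\title{The Oka principle with growth conditions\\
for vector bundles of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
We prove that every topological complex vector bundle on a smooth affine
variety, whatever its rank, is isomorphic to the image of an idempotent
matrix of holomorphic functions of finite order. It is therefore induced
by a map of finite order to a Grassmannian and has Schubert cycles of
finite order. In these two senses, this establishes the Oka principle
with growth conditions proposed by Griffiths, which Cornalba and
Griffiths proved for line bundles. We first give a version with bounds
of the theorem of Horrocks and Quillen. From it we deduce that a
holomorphic deformation of a vector bundle on a polynomial polyhedron is
trivialized by an isomorphism of controlled size. This allows us to make
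a real analytic bundle holomorphic, one real variable at a time.
\end{abstract}

\tableofcontents

\section{Introduction}

\nnpar{The main goal.}
Let $X\subset\C^N$ be a smooth, connected, closed algebraic subvariety.
A holomorphic function $f$ on $X$ has \emph{finite order} if
$|f(x)|\le\exp((2+|x|)^C)$ for some constant $C$. This notion does not
depend on the embedding.

By Grauert's theorem \cite{Gra}, every topological complex vector bundle
on $X$ has a holomorphic structure, unique up to isomorphism. The
theorem gives no information on the growth of the functions that
describe this structure. Polynomial growth is not enough, since it
produces algebraic bundles, whose Chern classes are constrained by Hodge
theory. We show that finite order always suffices.

\begin{theorem}\label{main}
Let $\cE$ be a topological complex vector bundle of rank $r\ge1$ on $X$.
There is a square matrix $e$ of holomorphic functions of finite order on
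$X$, with $e^2=e$, whose image is isomorphic to $\cE$.
\end{theorem}

No assumption is made on the rank, on the dimension of $X$, or on the
divisor at infinity.

\nnpar{Earlier work.}
Bundles of finite order were introduced by P.~Griffiths \cite{Gri}. His
working hypothesis, the \emph{Oka principle with growth conditions}, was
that every holomorphic vector bundle on an affine variety has a
structure of finite order. In \cite{CG}, M.~Cornalba and P.~Griffiths
considered four meanings of this phrase:
\begin{enumerate}
\item[(I)] the bundle has a hermitian metric whose curvature grows
polynomially;
\item[(II)] it is induced by a holomorphic map of finite order to a
Grassmannian;
\item[(III)] it has Schubert cycles of finite order;
\item[(IV)] it has transition matrices of finite order for a covering by
punctured polycylinders.
\end{enumerate}
They proved the principle for line bundles, and showed that (I) implies
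(II) in every rank. In \cite{Mai}, M.~Maican proved an analogue of this
implication for Finsler metrics; his introduction explains the
difficulties that arise in rank greater than one. We know of no
published proof of the principle beyond rank one. Theorem \ref{main} has
the following consequence.

\begin{corollary}\label{maincor}
Every holomorphic vector bundle on $X$ satisfies {\rm(II)} and
{\rm(III)}.
\end{corollary}

\nnpar{Homotopy invariance with bounds.}
On the part of $X$ of size $k$, the bound to be achieved is $\exp(k^C)$.
We call it \emph{moderate}. Most constructions raise the exponent $C$,
so only a bounded number of them may be performed in succession. The
usual proofs of Grauert's theorem do not have this property, because
they cut a homotopy into a number of small steps that depends on the
size of the data.

Our substitute is theorem \ref{HI}: a moderate holomorphic deformation
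of a vector bundle is moderately trivial. It is proved one real variable
at a time, like a Poincar\'e lemma, and at each stage a cocycle along
many parallel walls is split at once. There are three steps.

First, on a product we use the method of Horrocks and Quillen
\cite{Hor,Qui}. The estimates come from resultants, as in Suslin's
solution of Serre's problem \cite{Sus} and its effective version
\cite{FG}.

Second, for deformations of the trivial bundle on a polyhedron, we
reduce to a product by a non-abelian form of Oka's lifting to a
polycylinder \cite{Oka}.

Third, a bundle $E$ that is topologically non-trivial does not extend to
the polycylinder. We therefore compare $\SL(E)$ with $\SL_r$ through
homotopy groups in the style of Karoubi and Villamayor \cite{KV},
defined by homotopies whose parameter ranges over an exponentially large
disk. Conjugation acts trivially on these groups locally, and a
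Mayer--Vietoris argument shows that they do not depend on $E$.

The idea that homotopy invariance implies a gluing property for vector
bundles is familiar in algebraic geometry from the work of Schlichting
\cite{Sch} and of Asok, Hoyois and Wendt \cite{AHW}.

\nnpar{Discussion of results.}
The proof also produces transition matrices of finite order, for a
covering by balls of radius $(2+|x|)^{-C}$ rather than by the
polycylinders of (IV). We do not prove the pointwise curvature bound
(I). Nor do we prove that the structure of finite order is unique up to
an isomorphism of finite order. Our results concern existence.

\nnpar{Outline of the paper.}
Section \ref{s1} introduces moderate bundles and contains the analytic
lemmas. Section \ref{s2} treats cocycles on a product. Homotopy
invariance is proved in section \ref{s3}, and theorem \ref{main} and its
corollary in section \ref{s4}.

\section{Moderate vector bundles}\label{s1}

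In this section we fix a language for estimates and prove the lemmas on
which the later constructions rest.

\subsection{Polyhedra and growth conditions}

\nnpar{General notations.}
Every object is a family, depending on an index in an arbitrary set, and
a real number $k\ge2$ is attached to each index. We omit the index, and
all assertions are meant for $k$ sufficiently large. Dimensions, ranks
and the constants $C$ do not depend on the index.

A positive quantity is \emph{polynomial} if it is at most $k^C$, and
\emph{moderate} if it is at most $\exp(k^C)$. A \emph{margin} is a
quantity $0<\eps\le1$ with $1/\eps$ polynomial. The letter $K$ stands
for a polynomial quantity and $B$ for a moderate one; unless they have
been fixed, they may change from line to line. A product of polynomially
many moderate quantities is moderate.

Since the index set is arbitrary, any auxiliary parameter can be
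adjoined to the index. Thus a result applied to all the points or all
the slices of a set gives bounds and margins that are \emph{uniform} in
the point or the slice. We use this constantly.

\nnpar{Polyhedra.}
A \emph{box} $Q\subset\C^n=\R^{2n}$ is a product of compact intervals,
called its sides, with polynomially bounded end points. A side may be a
point. We write $Q^\eps$ for the open box obtained by enlarging each
side by $\eps$ at both ends.

\begin{definition}
A \emph{polyhedron} is a pair $P=(\phi,Q)$, where
\[
\phi=(x_1,\dots,x_N,\phi_1,\dots,\phi_m):\C^N\longrightarrow\C^{N+m}
\]
is a polynomial map that does not depend on the index, and
$Q\subset\C^{N+m}$ is a box. We put $P^\eps=\phi^{-1}(Q^\eps)$. An
object \emph{on $P$} is an object on $P^\eps$ for some margin $\eps$.
Two such objects are identified if they agree for a smaller margin.
\end{definition}

Boxes and products of polyhedra are polyhedra. The sets $P^\eps$ are
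bounded and pseudoconvex, and there is a margin $\delta$ such that the
ball $\BB(x,\delta)$ lies in $P^\eps$ for all $x\in P^{\eps/2}$. Hence
moderate $L^2$ bounds for holomorphic functions give moderate pointwise
bounds for them and their derivatives, on a smaller margin. The same is
true of polynomial bounds.

A \emph{subpolyhedron} is obtained by replacing $Q$ by a smaller box. An
assertion holds \emph{locally} if it holds on the family of all
$P_a=(\phi,\{a\})$, $a\in Q$. We say that $P$ has \emph{dimension} at
most $d$ if all but $d$ sides of $Q$, the same for every index, are
points.

\begin{definition}
A \emph{moderate bundle} on $P$ is a holomorphic vector bundle $E$ on
$P$ with a measurable hermitian norm, satisfying the following
condition. For some margins $\eps,\delta$ and every $x\in P^\eps$, there
is a holomorphic frame on $\BB(x,\delta)$ which, together with its dual
frame, has moderate norm.
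\end{definition}

Unless we say otherwise, sections and morphisms on $P$ are holomorphic
and of moderate norm, and isomorphisms have moderate inverses. We denote
by $\SL(E)$ the bundle of endomorphisms of determinant one.

\nnpar{Subdivisions.}
Let $\xi$ be a real coordinate of $\C^{N+m}$. A \emph{subdivision} of
$P$ is a partition $a_0,\dots,a_M$ of the corresponding side of $Q$,
whose gaps are at least a margin if $M>1$. It determines the
\emph{slabs} $P_i$, where $a_{i-1}\le\xi\le a_i$, and the \emph{walls}
$W_i$, where $\xi=a_i$ and $0<i<M$. For small margins,
$P_i^\eps\cap P_{i+1}^\eps=W_i^\eps$, and no other slabs meet. So
moderate bundles on the slabs, with isomorphisms on the walls, glue to a
moderate bundle on $P$.

If an object is given on each slice $\{\xi=a\}$, with a uniform margin,
then for a sufficiently fine subdivision the object attached to $a_i$ is
defined on the whole slab $P_i$.

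By a \emph{sheaf} we mean a rule that assigns sets to subpolyhedra, with
restriction maps and unique gluing along subdivisions.

\begin{definition}
A sheaf of groups $\cG$ \emph{splits} on $P$ if, for every subdivision
and every family $c_i\in\cG(W_i)$, there are $g_i\in\cG(P_i)$ with
$c_i=g_i^{-1}g_{i+1}$.
\end{definition}

The following induction goes back to Cartan \cite{Car}.

\begin{lemma}\label{cartan}
If $\cG$ splits on all subpolyhedra of $P$, then every $\cG$-torsor that
has sections locally has a section on $P$.
\end{lemma}

\begin{proof}
We use induction on the dimension. In dimension zero there is nothing to
prove. By induction there are sections on all the slices, hence sections
$t_i$ on the slabs of a subdivision. Write $t_i=c_it_{i+1}$ and
$c_i=g_i^{-1}g_{i+1}$. Then the sections $g_it_i$ glue.
\end{proof}

\subsection{Analytic lemmas}

\nnpar{Solving $\bar\partial$.}
Let $\eta$ be the affine coordinate of $\PP^1$. A bundle on
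$P\times\PP^1$ is called moderate if it is so in the charts $|\eta|\le2$
and $|1/\eta|\le2$. A holomorphic section on $P\times\C$ is
\emph{tempered} if its norm is at most $(2+|\eta|)^K$. A tempered
function is a polynomial in $\eta$ of polynomial degree, with moderate
coefficients.

\begin{lemma}\label{dbar}
\begin{enumerate}
\item[(i)] Let $E$ be a moderate bundle on $P$. There are a margin
$\eps$ and a moderate $B$ such that, for every pseudoconvex open set
$U\subset P^\eps$, every plurisubharmonic $\chi$ and every
$\bar\partial$-closed $E$-valued $(0,1)$-form $f$ on $U$, one can solve
$\bar\partial u=f$ with
\[
\int_U|u|^2e^{-\chi}\le B\int_U|f|^2e^{-\chi},
\]
provided that the right hand side is finite.
\item[(ii)] For a moderate bundle on $P\times\PP^1$ the same holds on
$U=P^\eps\times\C$, for $f$ supported in $|\eta|\le7$, with an extra
factor $(2+|\eta|)^{-K}$ in the left hand integrand.
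\item[(iii)] Every unit vector over $P^{\eps/2}$ in case {\rm(i)}, or
over $P^{\eps/2}\times\{|\eta|\le6\}$ in case {\rm(ii)}, is a value of a
moderate, respectively tempered, section.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps,\delta$ be as in the definition of a moderate bundle. Choose a
maximal $K^{-1/2}$-separated set of centers $a\in P^\eps$, and let
$|\cdot|_a$ be the flat metric on $E^*$ given by the frame on
$\BB(a,\delta)$. Let $\rho$ be the square of a standard cut-off function
supported in $\BB(0,\delta)$ and equal to $1$ on $\BB(0,\delta/2)$. For
a local holomorphic section $s$ of $E^*$ put
\[
w_a=e^{(K+1)|x|^2-K|x-a|^2}|s|_a^2,\qquad
|s|_H^2=\sum_a\rho(x-a)\,w_a .
\]
With $\omega=i\partial\bar\partial|x|^2$ we have
$i\partial\bar\partial\log w_a\ge\omega$ and
$\rho\,i\partial\bar\partial\log\rho\ge-C\delta^{-2}\omega$. So the Levi
form of the term of index $a$ is at least $w_a\omega$ if
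$|x-a|<\delta/2$, and at least $-C\delta^{-2}w_a\omega$ otherwise. In
the second case $w_a\le Be^{-K\delta^2/4}w_{a_0}$, where $a_0$ is the
center nearest to $x$ and $B$ does not depend on $K$. At most $CK^N$
terms occur. For a large polynomial $K$ it follows that $|s|_H^2$ is
plurisubharmonic for all $s$. Thus the dual of $H$ is a Griffiths
semipositive metric on $E$, within a moderate factor of the given norm.

By \cite{DS}, the induced metric on $E\otimes\det E$ is Nakano
semipositive. Applying the same construction to the line bundle
$\det E^*$ and taking the tensor product, we obtain a Nakano
semipositive metric on $E$, again within a moderate factor of the given
norm. Now (i) is H\"ormander's estimate for such metrics
\cite{Hoe,Dem}, with the weight $|x|^2+\chi$.

For (ii), use at each center the coordinates $(x,\eta)$ or $(x,1/\eta)$,
and replace $e^{(K+1)|x|^2}$ by $e^{CK|x|^2}(1+|\eta|^2)^{CK}$. The
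resulting metric is within a factor $(2+|\eta|)^{K}$ of the given norm.
Apply the estimate with the weight $|x|^2+\log(1+|\eta|^2)+\chi$.

For (iii), cut off a local section through the given vector at $z_0$,
and correct it using $\chi=2n\log|z-z_0|$, where $n$ is the dimension of
the domain. The correction vanishes at $z_0$.
\end{proof}

\nnpar{Partitions of unity.}
We use Skoda's division theorem \cite{Sko} in the following form. If
$U\subset\C^N$ is pseudoconvex, $\chi$ is plurisubharmonic and
$h=(h_1,\dots,h_p)$ is holomorphic, then $1=\sum b_\nu h_\nu$ with
holomorphic $b_\nu$ and
\begin{equation}\label{skoda}
\int_U|b|^2|h|^{-4N}e^{-\chi}\le2\int_U|h|^{-4N-2}e^{-\chi},
\end{equation}
provided that the right hand side is finite.

\begin{lemma}\label{select}
Let $\Sigma$ be a set of sections of a moderate bundle on $P^\eps$, with
a common moderate bound.
\begin{enumerate}
\item[(i)] There are polynomially many $s_\nu\in\Sigma$ such that, for
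all $s\in\Sigma$ and $x\in P^{\eps/2}$, we have
$|s(x)-\sum t_\nu s_\nu(x)|\le1/2$ for some numbers $|t_\nu|\le2$.
\item[(ii)] Assume that $\Sigma$ consists of functions and that, at each
point of $P^{\eps/2}$, one of them takes the value $1$. Then
$\sum b_\nu h_\nu^2=1$ on $P$, for polynomially many $h_\nu\in\Sigma$
and moderate $b_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $P^{\eps/2}$ by polynomially many balls whose doubles lie in
$P^\eps$ and carry frames. On each ball, the Taylor polynomial of degree
$D$ of an element of $\Sigma$ approximates it within $B2^{-D}$. These
polynomials span a space of dimension $O(D^N)$. Choose a basis among
them whose determinant is at least half of the supremum. By Cramer's
rule, all the others have coordinates bounded by $2$. Taking a large
polynomial $D$ and collecting the sections chosen for all the balls, we
get (i). In (ii) we obtain $\sum|h_\nu|\ge1/4$, and we apply
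\eqref{skoda} to the functions $h_\nu^2$.
\end{proof}

Let $E$ have rank $r$, let $\sigma:\cO^r\to E$ be given by $r$ sections,
and let $\vartheta$ be a section of $\det E^*$. Put
$h=\vartheta(\det\sigma)$. Cramer's rule gives a morphism
$\sigma^\sharp:E\to\cO^r$, polynomial in $\sigma$ and $\vartheta$, with
\begin{equation}\label{cramer}
\sigma\sigma^\sharp=h,\qquad\sigma^\sharp\sigma=h.
\end{equation}

\nnpar{Local contraction of matrices.}
A moderate matrix need not be close to a constant on any ball whose
radius is a margin. Nevertheless, it can be contracted there by a
tempered homotopy.

\begin{lemma}\label{contract}
Let $g:\BB(0,\eps)\to\SL_r(\C)$ be moderate and holomorphic, where
$\eps$ is a margin. There are a margin $\delta$ and a tempered map
$\Gamma:\BB(0,\delta)\times\C\to\SL_r(\C)$ with $\Gamma(\cdot,0)=1$ and
$\Gamma(\cdot,1)=g$.
\end{lemma}

\begin{proof}
Call $g$ contractible if the conclusion holds. Elementary matrices with
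moderate entries are contractible, and so is a product of a fixed number
of contractible matrices. If the leading principal minors of $g$ have
moderate inverses, Gaussian elimination writes $g$ as a product of a
fixed number of elementary matrices with moderate entries. With
pivoting, this applies to every constant $g$.

We use induction on the number $N$ of variables. After rescaling, we may
assume that $g$ is defined on $\BB(0,5)$ and that $g(0)=1$. Let $f$ be
the product of the leading principal minors. Then $\log|f|\le K$ and
$f(0)=1$, so the Riesz mass of $\log|f|$ in $\BB(0,4)$ is $O(K)$. By
Lelong's lower bound for the area of an analytic set, the zeros of $f$
in $\BB(0,3)$ are covered by $O(K\delta^{2-2N})$ balls of radius
$\delta$. Hence the vectors $v$ with $1\le|v|\le2$ whose circle
$\{e^{it}v\}$ comes within $2\delta$ of a zero form a set of volume
$O(K\delta)$. For a suitable margin $\delta$, some $v$ lies outside this
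set. On the $\delta$-neighborhood of its circle, the Riesz
representation gives $\log|f|\ge-CK\delta^{-2N}$.

Choose linear coordinates $(x',\eta)$, unitary up to the factor $|v|$,
in which this circle is $x'=0$, $|\eta|=1$. Near it, $g$ is a product of
a fixed number of elementary matrices. Truncating the Laurent series of
their entries, we obtain a Laurent polynomial $G(x',\eta)\in\SL_r$ of
polynomial degree such that $gG^{-1}$ is close to $1$ in the Wiener
algebra of the unit circle. Here the coefficients are bounded
holomorphic functions of $x'$ on a ball whose radius is a margin.

An element close to $1$ in this algebra factors as $h_+h_-$, where
$h_\pm$ are close to $1$, $h_+$ is holomorphic inside the circle, $h_-$
is holomorphic outside, and $h_-(\infty)=1$ (see \cite{ClG}). By
Liouville's theorem $\det h_\pm=1$. The matrix $H=h_+^{-1}g=h_-G$ is a
polynomial in $\eta$ of polynomial degree with moderate coefficients,
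and
\[
g=h_+\cdot\bigl(H(x',\eta)H(x',0)^{-1}\bigr)\cdot H(x',0).
\]
The first factor is contractible because it is close to $1$. The second
is contracted by scaling $\eta$. The third is contractible by induction.
\end{proof}

\section{Cocycles on a product}\label{s2}

We now split cocycles in the case where the subdivided variable belongs
to a factor on which the bundle does not depend. Throughout this
section, $E$ is a moderate bundle of rank $r\ge2$ on a polyhedron $S$.

\subsection{The theorem of Horrocks and Quillen with bounds}

Consider concentric circles in $1/2<|\eta|<2$, separated by a margin.
They divide $\C$ into rings, numbered from the origin outwards; the
first is a disk and the last is unbounded. Let $c_i$ be a moderate
section of $\SL(E)$ on the product of $S$ with a neighborhood of the
$i$-th circle whose width is a margin.

\begin{theorem}\label{HQ}
There are tempered sections $g_i$ of $\SL(E)$, on the products of $S$
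with the rings enlarged by a margin, such that $c_i=g_i^{-1}g_{i+1}$ and
$g_1=1$ for $\eta=0$.
\end{theorem}

\begin{proof}
The $c_i$ glue copies of $E$ into a moderate bundle $V$ on
$S\times\PP^1$. We have $\det V=\det E$, and $V=E$ near $\eta=0$ and for
$|\eta|\ge3$. We must find a tempered isomorphism $E\to V$ on
$S\times\C$, of determinant one, that is the identity for $\eta=0$.

\nnpar{Sections.}
By lemmas \ref{dbar} (iii) and \ref{select} (i), there are polynomially
many tempered sections $v_\nu$ of $V$ such that every unit vector over
$|\eta|\le5$ is a combination of their values with coefficients bounded
by $4$.

Fix a point $s\in S^\eps$, where $\eps$ is a small margin. Choose
sections $e_1,\dots,e_r$ of $E$ that are orthonormal at $s$, and a
section $\vartheta$ of $\det E^*$ with
$\vartheta(e_1\wedge\dots\wedge e_r)(s)=1$. Cut off $\eta^De_l$ in
$3\le|\eta|\le4$ and correct it by lemma \ref{dbar} (ii). This gives
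tempered sections $w_l$ with
\[
|w_l-\eta^De_l|\le4^D(2+|\eta|)^K\qquad\text{for }|\eta|\ge5,
\]
where $K$ does not depend on $D$. Fix a polynomial $D$ so large that,
for $|\eta|\ge5$, this error and $\sum|v_\nu|$ are both at most
$|\eta|^{D-1}/r$.

\nnpar{General position.}
We choose successively $\sigma_l=w_l+\sum_\nu t_{l\nu}v_\nu$, for
$1\le l\le r-1$ and with $|t_{l\nu}|\le1$, in such a way that
$|\sigma_1\wedge\dots\wedge\sigma_l|\ge1/B$ on the disk
$\{s\}\times\{|\eta|\le5\}$.

Suppose that $\sigma_1,\dots,\sigma_{l-1}$ have been chosen, and let the
$t_{l\nu}$ be independent and uniform in the unit disk. At a given
point, the quotient of $V$ by $\sigma_1,\dots,\sigma_{l-1}$ has
dimension at least two. So the images of some two of the $v_\nu$ have a
wedge product of norm at least $1/B$. The probability that
$|\sigma_1\wedge\dots\wedge\sigma_l|\le\tau$ at this point is therefore
at most $B\tau^4$. On the other hand, if this inequality holds at one
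point and $\tau$ is small, then the norm is at most $B\tau$ on a subset
of the disk of area at least $\tau^2$, by Cauchy's estimate. By Fubini's
theorem this has probability at most $B\tau^2$, which is less than one
for a suitable $\tau$ with moderate inverse.

\nnpar{A resultant.}
For a tempered section $v$, consider the tempered function
$\Delta(v)=\vartheta(\sigma_1\wedge\dots\wedge\sigma_{r-1}\wedge v)$.
The polynomial $q=\Delta(w_r)$ has degree at most $rD$. At $s$ it is
monic of degree $rD$, and its roots $\eta_j$ lie in $|\eta|<5$. At each
of these roots some $\Delta(v_\nu)$ has modulus at least $1/B$. Since
there are polynomially many roots, a random choice gives a combination
$v$ of the $v_\nu$ such that $q'=\Delta(v)$ satisfies
$|q'(s,\eta_j)|\ge1/B$ for all $j$.

The resultant of $q$ and $q'$ is a determinant of polynomial size with
moderate entries. It equals $\alpha q+\alpha'q'$ with tempered
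$\alpha,\alpha'$, and at $s$ its modulus is
$\prod_j|q'(s,\eta_j)|\ge1/B$. Let $\sigma_r$ be $\alpha w_r+\alpha'v$
divided by the value of the resultant at $s$. Then
$\psi=(\sigma_1,\dots,\sigma_r):\cO^r\to V$ is tempered, the function
$h=\vartheta(\det\psi)$ does not depend on $\eta$, and $h(s)=1$.

\nnpar{Patching.}
All these bounds are uniform in $s$. By lemma \ref{select} (ii), there
are polynomially many such pairs $(\psi_\nu,h_\nu)$, and moderate
functions $b_\nu$ on $S$, with $\sum b_\nu h_\nu^2=1$. Put
$z_\nu=\eta\sum_{l\le\nu}b_lh_l^2$. Where $h_\nu\ne0$, define
\[
\Phi_\nu=\psi_\nu(z_\nu)\psi_\nu(z_{\nu-1})^{-1}
=h_\nu^{-1}\psi_\nu(z_\nu)\psi_\nu^\sharp(z_{\nu-1}).
\]
It maps the fiber of $V$ over $z_{\nu-1}$ to the fiber over $z_\nu$, and
its determinant is one.

Let $\Lambda=(2+|\eta|)^K$, with $K$ large. If $|h_\nu|\ge1/\Lambda$,
then $|\Phi_\nu|\le\Lambda^3$. Otherwise
$z_\nu-z_{\nu-1}=b_\nu h_\nu^2\eta$ is so small that both points lie in
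one ball with a frame. In this frame
\[
\Phi_\nu-1=h_\nu^{-1}\bigl(\psi_\nu(z_\nu)-\psi_\nu(z_{\nu-1})\bigr)
\psi_\nu^\sharp(z_{\nu-1})=O(\Lambda^C|h_\nu|).
\]
Hence $\Phi_\nu$, extended by the identity where $h_\nu=0$, is
holomorphic and tempered. The composition of all the $\Phi_\nu$ maps the
fiber over $0$ to the fiber over $\eta$, and is the required
isomorphism.
\end{proof}

\subsection{Cocycles along parallel walls}

\nnpar{Large cubes.}
For a moderate $L\ge2$ and $j\ge0$, put
\[
T^j_L=\{\mu\in\C^j:\ |\re\mu_l|\le L,\ |\im\mu_l|\le L\}.
\]
We call it a \emph{large cube}, and regard it as a box by means of the
coordinates $\mu/L$. Its \emph{faces} are the complex hyperplanes
$\mu_l=0$ and $\mu_l=1$.

\begin{proposition}\label{product}
Let $T$ be a large cube, and let $Q_0\subset\C$ be a box, subdivided
into slabs $Q_{0,i}$ with walls $I_i$. Let $c_i$ be sections of $\SL(E)$
on $S\times T\times I_i$, equal to $1$ on the faces of $T$. Then
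$c_i=g_i^{-1}g_{i+1}$, with sections $g_i$ of $\SL(E)$ on
$S\times T\times Q_{0,i}$ that are equal to $1$ on the faces.
\end{proposition}

\begin{proof}
After an affine change of the coordinate $\zeta$ of $Q_0$, with a
polynomial scale factor, we may assume that $Q_0\subset\{|\zeta|<1/4\}$
and $I_i=a_i+\sqrt{-1}\,[b_0,b_1]$. Let $\eps$ be a small margin for the
$c_i$.

\nnpar{Closing up the walls.}
Let $J=[b_0-\eps/2,b_1+\eps/2]$, and let $\beta:\R\to J$ be a
$2\pi$-periodic $1$-Lipschitz function that is the identity on $J$. Put
\[
\beta_K(w)=\sqrt{K/\pi}\int_\R\beta(t)e^{-K(w-t)^2}dt .
\]
This function is entire and periodic. For $|\im w|\le1/K$ it takes
values within $2/K$ of $J$. If moreover $\re w$ is within $\eps/4$ of
$[b_0,b_1]$, then $|\beta_K(w)-w|\le Ce^{-K\eps^2/16}$. Define
\[
\tilde c_i(a_i+\sqrt{-1}\,w)=c_i(a_i+\sqrt{-1}\,\beta_K(w)).
\]
This is a function of $\eta=e^\zeta$ near the circle $|\eta|=e^{a_i}$.
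Over $I_i^{1/K}$ it differs from $c_i$ by at most $Be^{-K\eps^2/16}$,
where $B$ does not depend on $K$. The polynomial $K$ is chosen below.

Theorem \ref{HQ}, applied on $S\times T$, gives
$\tilde c_i=\tilde g_i^{-1}\tilde g_{i+1}$. On a face we have
$\tilde c_i=1$, so there the $\tilde g_i$ glue to a tempered function of
$\eta\in\C$, equal to $1$ at $\eta=0$. Denote by $\gamma_0$ and
$\gamma_1$ these functions for the faces $\mu_1=0$ and $\mu_1=1$.
Multiply all the $\tilde g_i$ on the left by the inverse of the tempered
section
\[
\gamma_0((1-\mu_1)\eta)\,\gamma_1(\mu_1\eta).
\]
They become $1$ on these two faces. Repeat this for $\mu_2,\dots,\mu_j$.
Each step preserves what has been achieved on the earlier faces. So we
may assume that $\tilde g_i=1$ on all the faces.

\nnpar{Removing the error.}
Let $V$ be the bundle on $S\times T\times Q_0$ glued by the $c_i$, with
the tautological isomorphisms $\varphi_i:E\to V$ on the slabs, so that
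$c_i=\varphi_i^{-1}\varphi_{i+1}$. The important point is that $V$ does
not depend on $K$. Put $u_i=\varphi_i\tilde c_i\varphi_{i+1}^{-1}$ and
$\varpi=\prod_l\mu_l(1-\mu_l)$. Then $u_i=1+\varpi u_i'$, and both
$u_i-1$ and $u_i'$ are bounded by $Be^{-K\eps^2/16}$. For $u_i'$ this
follows from the maximum principle in $\mu$.

Work on $(S\times T)^{\eps'}\times Q_0^{1/K}$, where the margin $\eps'$
does not depend on $K$. A partition of unity in $\re\zeta$ and lemma
\ref{dbar} (i) solve the additive Cousin problem for $\End V$ by a
linear operator whose $L^2$ norm is at most $BK$. For a large polynomial
$K$, a Neumann series therefore solves
\[
w_{i+1}-w_i=u_i'+w_i(u_i-1).
\]
The endomorphisms $v_i=1+\varpi w_i$ satisfy $v_{i+1}=v_iu_i$. After
halving the margins, $|v_i-1|\le BK^Ce^{-K\eps^2/16}$, which is small.
The functions $\det v_i$ glue; dividing by their $r$-th root close to
$1$, we may assume that $\det v_i=1$.

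The maps $v_i\varphi_i\tilde g_i^{-1}$ agree on the walls and define an
isomorphism $\Psi:E\to V$. The sections
$g_i=\Psi^{-1}\varphi_i=\tilde g_i\varphi_i^{-1}v_i^{-1}\varphi_i$ have
the required properties.
\end{proof}

\begin{remark}\label{normalize}
Suppose that $S$ has as a factor a box containing $0$, with coordinate
$y$, on which $E$ does not depend, and that $c_i=1$ for $y=0$. Then the
$g_i|_{y=0}$ glue. Replacing $g_i$ by $(g_i|_{y=0})^{-1}g_i$, we can
arrange that also $g_i=1$ for $y=0$. This can be done for several such
coordinates in turn.
\end{remark}

\section{Homotopy invariance}\label{s3}

This section is devoted to the following theorem. The coordinate of the
second factor is denoted by $\lambda$. Recall that an object on
$P\times\{0\}$ is defined for $|\lambda|$ less than a margin.

\begin{theorem}\label{HI}
\begin{enumerate}
\item[(i)] A moderate bundle on $P\times\{0\}$ is isomorphic to the
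pull-back of its restriction $E$ to $\lambda=0$, by an isomorphism that
is the identity for $\lambda=0$.
\item[(ii)] The restrictions to $\lambda=0$ and $\lambda=1$ of a
moderate bundle on $P\times[0,1]$ are isomorphic.
\end{enumerate}
\end{theorem}

By lemma \ref{cartan}, the task is to split cocycles of automorphisms of
$E$ that equal $1$ for $\lambda=0$.

\subsection{The trivial bundle}

Fix a large cube $T$. For a polyhedron $P$, let $\cG(P)$ be the group of
moderate holomorphic maps $P\times\{0\}\times T\to\SL_r(\C)$ that equal
$1$ for $\lambda=0$ and on the faces of $T$.

\begin{proposition}\label{trivial}
Let $P=(\phi,Q)$ be a polyhedron.
\begin{enumerate}
\item[(i)] Every element of $\cG(P)$ is the pull-back by $\phi$ of an
element of $\cG(Q)$.
\item[(ii)] The sheaf $\cG$ splits on $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the number $m$ of functions $\phi_1,\dots,\phi_m$,
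for all $N$ at once. For a given $m$, (i) implies (ii): extend the
cocycle to the walls of $Q$, split it there by proposition
\ref{product} and remark \ref{normalize}, and pull back. For $m=0$, (i)
is empty.

Let $m>0$ and let $u\in\cG(P)$ be defined with margin $\eps$. We omit
the variable $\mu$. Let $P'$ be the polyhedron in the variables $(x,w)$
with the same box $Q$, in which the function $\phi_m$ is replaced by the
new coordinate $w$. Put $\psi=w-\phi_m(x)$, and let $Y$ be a square of
polynomial size that contains $0$ and all the values of $\psi$ on
$(P')^1$. Denote the coordinate of $Y$ by $y$ and the last complex
factor of $Q$ by $Q_m$. Cover $(P'\times Y)^{\eps/4}$ by the two open
sets
\[
U_1=\{\phi_m(x)\in Q_m^\eps\},\qquad
U_2=\{\phi_m(x)\notin\overline{Q_m^{\eps/2}}\}.
\]
On $U_1\cap U_2$ we have $x\in P^\eps$ and $|\psi|\ge\eps/4$. So
$y/\psi$ is \emph{polynomially} bounded there, and
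\[
t=u(x,\lambda y/\psi)
\]
is defined for $|\lambda|$ less than a margin.

Consider the pairs $(g_1,g_2)$ of moderate maps to $\SL_r(\C)$ over
$U_1$ and $U_2$, equal to $1$ for $\lambda=0$ and on the faces, with
$g_1t=g_2$. They form a $\cG$-torsor on $P'\times Y$. It has sections
locally, because every subset whose diameter is a small enough margin
lies in $U_1$ or in $U_2$. The polyhedron $P'\times Y$ involves only
$m-1$ functions. By induction and lemma \ref{cartan}, there is a global
pair $(g_1,g_2)$. As $t=1$ for $y=0$, we may assume that $g_1=g_2=1$ for
$y=0$.

Now substitute $y=\psi$, so that $t$ becomes $u$. The maps $g_1u$ on
$U_1$ and $g_2$ on $U_2$ glue to an element of $\cG(P')$. On the graph
$w=\phi_m(x)$ we have $\psi=0$, so this element restricts to $u$. By
induction it comes from $\cG(Q)$.
\end{proof}

\subsection{Arbitrary bundles}

\nnpar{Paths and loops.}
Fix a moderate bundle $E$ of rank $r\ge2$ on $P$. By lemmas \ref{dbar}
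(iii) and \ref{select} (ii), there are polynomially many triples
$(\sigma_\nu,\sigma_\nu^\sharp,h_\nu)$ as in \eqref{cramer}, and
functions $b_\nu$, with
\[
\sum_\nu b_\nu h_\nu^2=1 .
\]
We use the same data on all the subpolyhedra of $P$. Fix a moderate
$A\ge10$ that bounds $\sum(1+|b_\nu|)(1+|h_\nu|)^2$. The number $A^k$ is
moderate as well.

Let $F$ be $E$ or $\cO^r$, and let $P'$ be a subpolyhedron. Consider
sections of $\SL(F)$ on $P'\times\{0\}\times T^j_L$ that equal $1$ for
$\lambda=0$, where $L=A^{k-C}$ for some constant $C$. We identify two of
them if they agree for a larger $C$. Let
\begin{itemize}
\item $\cZ^F_j(P')$, for $j\ge0$, be the group of those that equal $1$
on all the faces;
\item $\cN^F_j(P')$, for $j\ge1$, be the group of those that equal $1$
on all the faces except possibly $\mu_j=1$.
\end{itemize}
Restriction to the last face is a homomorphism
$\ev:\cN^F_{j+1}\to\cZ^F_j$ with kernel $\cZ^F_{j+1}$. Its image is a
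normal subgroup, since $\cZ_j^F$ acts on $\cN^F_{j+1}$ by conjugation.

\begin{proposition}\label{paths}
The sheaves $\cN^F_j$ split on all the subpolyhedra of $P$.
\end{proposition}

\begin{proof}
We treat $F=E$. For $F=\cO^r$, use the single triple $(1,1,1)$. To ease
notation, let the subpolyhedron be $P$. Write $Q=Q'\times Q_0$ and
$\phi=(\phi',\phi_0)$, where $Q_0$ is the complex factor that is
subdivided, with coordinate $\zeta$. Let $W$ be a wall, with box
$Q'\times I$, and let $n\in\cN^E_j(W)$ be defined on $T^j_L$. We extend
$n$ to $P\times I$, where $\zeta\in I$ is now an independent variable.

Display only the variable $z=\mu_j$, and write
\[
n(z+w)n(z)^{-1}=1+w\,n'(z,w),\qquad t_\nu=\sum_{l\le\nu}b_lh_l^2 .
\]
For $z\in T^1_{L/A^4}$ and $y\in T^1_{L/A^2}$, put
\[
\theta_\nu(z,y)=1+y\,\sigma_\nu^\sharp\,
n'(t_{\nu-1}z,h_\nu y)\,\sigma_\nu .
\]
This is an $r\times r$ matrix. Its determinant is one, by \eqref{cramer}
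and the identity $\det(1+MM')=\det(1+M'M)$. It equals $1$ for
$\lambda=0$, for $y=0$ and on the faces of $T_L^{j-1}$.

Apply proposition \ref{trivial} (i) to the product of $W$ with the two
squares, and to the cube $T_L^{j-1}$. It extends $\theta_\nu$ to a
matrix $\Theta_\nu$ over $Q'\times I$. After dividing by its value at
$y=0$, we can write $\Theta_\nu=1+y\Theta_\nu'$. On $P\times I$ define
\[
\tilde n_\nu=1+b_\nu z\,\sigma_\nu\,
\Theta_\nu'\bigl(\phi'(x),\zeta;z,b_\nu h_\nu z\bigr)\,\sigma_\nu^\sharp .
\]
The same identity shows that $\det\tilde n_\nu=1$. For $\zeta=\phi_0(x)$
we find
\[
\tilde n_\nu=1+b_\nu h_\nu^2z\,n'(t_{\nu-1}z,b_\nu h_\nu^2z)
=n(t_\nu z)\,n(t_{\nu-1}z)^{-1}.
\]
Let $\tilde n$ be the product of the $\tilde n_\nu$ in decreasing order
of $\nu$. It is moderate, and it restricts to $n(z)n(0)^{-1}=n(z)$. It
equals $1$ for $\lambda=0$, for $z=0$ and on the faces of $T_L^{j-1}$.

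Given a cocycle, extend it in this way on all the walls. Split the
result on $P\times Q_0$ by proposition \ref{product} and remark
\ref{normalize}, and substitute $\zeta=\phi_0(x)$.
\end{proof}

\nnpar{Local classes.}
Let $u\in\cZ^F_j(P')$. Restrict $u$ to the family of all $P'_a$ and
express it in moderate frames of $F$. We denote by $[u]$ its class in
the group $\cZ_j^{\cO^r}/\ev\cN_{j+1}^{\cO^r}$ of this family.

This class does not depend on the frames. Indeed, a change of frames
conjugates $u$ by a moderate matrix $g$ on a ball, and after dividing by
an $r$-th root of $\det g$ we may assume that $\det g=1$. If $\Gamma$ is
given by lemma \ref{contract}, then
$\Gamma(\mu_{j+1})u\Gamma(\mu_{j+1})^{-1}u^{-1}$ belongs to
$\cN_{j+1}^{\cO^r}$, and its image under $\ev$ is $gug^{-1}u^{-1}$.

Thus $u\mapsto[u]$ is a homomorphism that commutes with restriction and
vanishes on $\ev\cN^F_{j+1}$. Its target is the same for $F=E$ and for
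$F=\cO^r$. An equality of local classes on a slice holds with a uniform
margin, so it remains true on a sufficiently thin slab.

\begin{proposition}\label{loops}
Let $F,F'\in\{E,\cO^r\}$ and $j\ge0$. On every subpolyhedron of $P$:
\begin{enumerate}
\item[(a)] if $u\in\cZ^F_j$ and $[u]=1$, then $u\in\ev\cN^F_{j+1}$;
\item[(b)] for every $v\in\cZ^{F'}_j$ there is $u\in\cZ^F_j$ with
$[u]=[v]$;
\item[(c)] the sheaf $\cZ^F_j$ splits.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the dimension of the subpolyhedron, for all $j$ at
once. In dimension zero both bundles have frames and there are no walls,
so the assertions are clear. Assume them for slices.

We begin with (c). Let $c_i\in\cZ^F_j(W_i)$. By (b) on the walls, choose
$c_i'\in\cZ^{\cO^r}_j(W_i)$ with $[c_i']=[c_i]$. By proposition
\ref{trivial} (ii), $c_i'=(g_i')^{-1}g_{i+1}'$. Apply (b) to the
restrictions of the $g_i'$ to all the slices of their slabs. Then refine
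the subdivision, putting $c_i=c_i'=1$ on the new walls. We obtain
elements $g_i\in\cZ^F_j(P_i)$ with $[g_i]=[g_i']$.

Now $[g_ic_ig_{i+1}^{-1}]=1$. By (a) on the walls,
$g_ic_ig_{i+1}^{-1}=\ev n_i$ with $n_i\in\cN^F_{j+1}(W_i)$. By
proposition \ref{paths}, $n_i=f_i^{-1}f_{i+1}$. The elements
$(\ev f_i)g_i$ split the cocycle. They agree on the new walls, so they
also split it for the original subdivision.

We prove (a). By induction, $u=\ev n_i$ on the slabs of some
subdivision. The elements $n_in_{i+1}^{-1}$ lie in $\cZ^F_{j+1}(W_i)$.
By (c), which has just been proved for all $j$, they equal
$g_i^{-1}g_{i+1}$ with $g_i\in\cZ^F_{j+1}(P_i)$. The $g_in_i$ glue to an
element whose image under $\ev$ is $u$.

Finally we prove (b). By induction there are $u_i$ on the slabs of some
subdivision with $[u_i]=[v]$. By (a) on the walls,
$u_iu_{i+1}^{-1}=\ev n_i$. By proposition \ref{paths},
$n_i=f_i^{-1}f_{i+1}$. The elements $(\ev f_i)u_i$ glue to the required
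$u$.
\end{proof}

\nnpar{Proof of theorem \ref{HI}.}
The isomorphisms in (i) form a torsor under the sheaf of automorphisms
of $E$ over $P\times\{0\}$ that equal $1$ for $\lambda=0$. Local frames
show that it has sections locally. By lemma \ref{cartan} it suffices to
prove that this sheaf splits.

Write a cocycle as $c_i=e^{\ell_i}c_i'$, where
$\ell_i=\frac1r\log\det c_i$ vanishes for $\lambda=0$. If $r=1$ then
$c_i'=1$. Otherwise $c_i'\in\cZ^E_0(W_i)$ splits by proposition
\ref{loops} (c). The real part of $\ell_i$ is polynomially bounded. By
the Borel--Carath\'eodory inequality in $\lambda$, so is $\ell_i$, on a
smaller margin. On a bounded pseudoconvex set, $\bar\partial$ can be
solved in $L^2$ with a constant proportional to the diameter \cite{Hoe}.
Hence $\ell_i=f_{i+1}-f_i$ with polynomially bounded holomorphic $f_i$,
which we may take to vanish for $\lambda=0$. The functions $e^{\pm f_i}$
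are moderate. This proves (i).

For (ii), apply (i) at all the points of $[0,1]$. The restrictions to
two points whose distance is less than a fixed margin are isomorphic.
Compose polynomially many of these isomorphisms. \hfill$\square$

\section{Vector bundles of finite order}\label{s4}

We first show that moderate bundles on a polyhedron are classified by
their pull-backs to a totally real copy of it. On this copy, a given
topological bundle is easily made moderate.

\subsection{Elimination of a real parameter}

Let $P=(\phi,Q)$ be a polyhedron, $\xi$ a real coordinate and $[a,b]$
the corresponding side of $Q$. Write $\xi\circ\phi=\re\ell$, where
$\ell$ is a component of $\phi$ or such a component times $-\sqrt{-1}$.
Introduce a new complex variable $p$, and put
\[
\widehat P^\eps=\{(x,p)\in P^\eps\times[a,b]^\eps:\
|\re(p-\ell(x))|<\eps\}.
\]
This defines a polyhedron $\widehat P$: the additional function is
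$p-\ell$, and its box is a sufficiently long segment of the imaginary
axis. Let $\pi(x,p)=x$.

\begin{proposition}\label{eliminate}
The map $\pi^*$ is a bijection from the isomorphism classes of moderate
bundles on $P$ to those on $\widehat P$.
\end{proposition}

\begin{proof}
Let $\widehat E$ be a moderate bundle on $\widehat P$. For $t\in[a,b]$,
it is defined on the product of the slice $\{\xi=t\}$ with the box
$\{t\}$. By theorem \ref{HI} (i), it is isomorphic there to the
pull-back of $\widehat E|_{p=t}$, uniformly in $t$. Choose a fine
subdivision and put $E_i=\widehat E|_{p=a_i}$, a bundle on $P_i$. Then
$\widehat E$ is glued from the $\pi^*E_i$ by isomorphisms
$\gamma_i(x,p):E_{i+1}\to E_i$, defined on $W_i\times\{a_i\}$. The
isomorphisms
\[
\gamma_i\bigl(x,a_i+\lambda(p-a_i)\bigr)
\]
define a moderate bundle on $\widehat P\times[0,1]$. For $\lambda=1$ it
is $\widehat E$, and for $\lambda=0$ it is a pull-back from $P$.
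Surjectivity follows from theorem \ref{HI} (ii).

Now let $\Phi(x,p):\pi^*E\to\pi^*E'$ be an isomorphism. For a fine
subdivision, $\Phi(x,a_i)$ identifies $E$ with $E'$ on $P_i$. Glue the
restrictions of $E$ to the slabs by
\[
\Phi(x,a_i)^{-1}\,\Phi\bigl(x,a_i+\lambda(a_{i+1}-a_i)\bigr).
\]
We obtain a moderate bundle on $P\times[0,1]$, which is $E$ for
$\lambda=0$ and is isomorphic to $E'$ for $\lambda=1$. So $E\cong E'$.
\end{proof}

\subsection{Proof of the main theorem}

Let $X\subset\C^N=\R^{2N}$ be the zero set of the polynomial map
$f=(f_1,\dots,f_m)$. We take as index a large real number $R$, with
$k=R$. Let $P_R$ be the polyhedron with $\phi=(x,f)$ and
$Q=[-R,R]^{2N}\times\{0\}$. Apply the construction above to the $2N$
real coordinates of $x$ in succession. We obtain a polyhedron
$\widehat P_R$ in the variables $(x,p)\in\C^N\times\C^{2N}$, on which
$p$ is within a margin of the real point $x\in\R^{2N}$.

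\nnpar{A real analytic model.}
We use standard facts of semialgebraic geometry, for which we refer to
\cite{BCR}. The variety $X$ has a semialgebraic deformation retraction
onto a compact subset. On this subset, describe $\cE$ by a family of
orthogonal projections, approximate the family by a hermitian matrix of
real polynomial maps, and take the spectral projection. Compose with the
retraction and extend to $\R^{2N}$. We obtain a bounded, continuous,
semialgebraic matrix function $e_0$ on $\R^{2N}$, whose restriction to
$X$ is a family of orthogonal projections with image isomorphic to
$\cE$.

A positive semialgebraic function of $R$ is at least $R^{-C}$ for large
$R$. Hence, given a small constant $\tau$, there is a margin
$\delta=R^{-C}$ such that $e_0$ varies by less than $\tau$ on the balls
of radius $\delta$ that meet $[-2R,2R]^{2N}$. For the same reason, there
is a margin $\eps$ such that $P_R^\eps$ lies within $\delta$ of $X$. Put
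\[
e_R(p)=(K/\pi)^N\int_{\R^{2N}}e_0(y)\,e^{-K\sum_l(p_l-y_l)^2}\,dy .
\]
For a large polynomial $K$, and a margin much smaller than $1/K$, this
entire function satisfies $|e_R(p)-e_0(x)|\le3\tau$ on $\widehat P_R$.
So it is within $4\tau$ of an orthogonal projection of rank $r$. Its
spectral projection for the eigenvalues near $1$ is holomorphic and
bounded. By Cauchy's estimate, the image $\widehat E_R$ of this
projection is a moderate bundle on $\widehat P_R$.

If two idempotents are close, each maps the image of the other
isomorphically onto its own, with bounds. Therefore
$\widehat E_{2R}\cong\widehat E_R$ on $\widehat P_R$. Likewise, the
restriction of $\widehat E_R$ to the points $(x,p)$ with
$p=x\in X\cap[-R,R]^{2N}$ is topologically isomorphic to $\cE$.

\nnpar{A bundle on a tube.}
Apply proposition \ref{eliminate} $2N$ times. By surjectivity, there are
moderate bundles $E_R$ on $P_R$ that pull back to $\widehat E_R$. They
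are topologically isomorphic to $\cE$ on $X\cap[-R,R]^{2N}$. By
injectivity, there are moderate isomorphisms
\begin{equation}\label{dyadic}
E_{2R}|_{P_R}\cong E_R .
\end{equation}

Call \emph{tube} a set $\Omega=\{|f(x)|^2(2+|x|^2)^C<1\}$, and
\emph{weight} a function $\varphi=(2+|x|^2)^C$, with $C\ge1$. Tubes are
pseudoconvex neighborhoods of $X$, and weights are plurisubharmonic.
Each tube contains the balls $\BB(x,1/\varphi(x))$, for a suitable
weight and all $x$ in a smaller tube.

Let $\|x\|$ be the maximum norm of $\R^{2N}$. Fix a large $n_0$, and
cover a tube $\Omega$ by
\[
\Omega_{n_0}=\Omega\cap\{\|x\|<2^{n_0}\},\qquad
\Omega_n=\Omega\cap\{2^{n-2}<\|x\|<2^n\}\quad(n>n_0).
\]
Only consecutive sets meet. If the tube is thin enough, $E_{2^n}$ is
defined on $\Omega_n$, and \eqref{dyadic} glues these bundles into a
holomorphic bundle $E$ on $\Omega$. We have $E|_X\cong\cE$, because
$\Omega_{n_0}$ contains a deformation retract of $X$. Moreover, for some
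weight $\varphi$ and every $x$ in a smaller tube, $E$ has a frame on
$\BB(x,1/\varphi(x))$ which, together with its dual, is bounded by
$e^{\varphi(x)}$.

\nnpar{Global sections.}
From now on we shrink the tube and enlarge the weight finitely many
times without changing the notation. The proof of lemma \ref{dbar}
applies to $E$. At a center $a$, one takes for $1/\delta$ and $K$
suitable powers of $2+|a|$, and one replaces $(K+1)|x|^2$ by a large
weight. This gives a Nakano semipositive metric within a factor
$e^\varphi$ of the given norm.

Consequently there is a Hilbert space $\mathcal H$ of holomorphic
sections of $E$, defined by a weighted $L^2$ norm, with the following
property on a smaller tube. Evaluation at $x$ has norm at most
$e^{\varphi(x)}$, and has a right inverse of norm at most
$e^{\varphi(x)}$. The same holds for $\det E^*$.

Multiply an orthonormal basis of $\mathcal H$ by independent standard
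complex Gaussian variables, and sum. The series converges in mean square
in an $L^2$ space with a larger weight. So it is almost surely a
holomorphic section bounded by a multiple of $e^\varphi$. Its value at
$x$ is a Gaussian vector whose covariance is at least
$e^{-2\varphi(x)}$.

Take $r$ independent such sections $\sigma$ of $E$ and an independent
such section $\vartheta$ of $\det E^*$, and put
$h=\vartheta(\det\sigma)$. The modulus of the determinant of a standard
complex Gaussian matrix is distributed as a product of norms of
independent Gaussian vectors, so its inverse has finite expectation.
Hence the expectation of $|h(x)|^{-1}$ is at most $e^{\varphi(x)}$.

Now take $4N+2$ independent copies $(\sigma_\nu,\vartheta_\nu,h_\nu)$.
Since
\[
\Bigl(\sum_\nu|h_\nu|^2\Bigr)^{-(2N+1)}\le\prod_\nu|h_\nu|^{-1},
\]
the right hand side of \eqref{skoda} has finite expectation when $\chi$
is a large weight. Fix a sample for which it is finite. We obtain
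holomorphic functions $b_\nu$ with $\sum b_\nu h_\nu=1$. By
\eqref{skoda} and the mean value inequality, they have finite order on
$X$.

Let $\iota=(\sigma_\nu^\sharp)_\nu:E\to\cO^{(4N+2)r}$ and
$\kappa=(b_\nu\sigma_\nu)_\nu:\cO^{(4N+2)r}\to E$. By \eqref{cramer},
$\kappa\iota=1$. Thus $e=\iota\kappa$ is an idempotent matrix whose
entries have finite order on $X$, and its image is isomorphic to
$E|_X\cong\cE$. This proves theorem \ref{main}. \hfill$\square$

\subsection{Grassmannians and Schubert cycles}

Let $d=\dim X$, let $\beta=i\partial\bar\partial|x|^2$, and let $\omega$
be the Fubini--Study form of a Grassmannian in its Pl\"ucker embedding.
A holomorphic map $\gamma$ from $X$ to the Grassmannian has
\emph{finite order} if the integral of $\gamma^*\omega\wedge\beta^{d-1}$
over $X\cap\BB(0,R)$ is $O(R^C)$. An analytic subset of $X$ of pure
dimension has \emph{finite order} if its volume in $\BB(0,R)$ is
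$O(R^C)$.

\nnpar{Proof of corollary \ref{maincor}.}
By theorem \ref{main} and Grauert's theorem, the given bundle is
holomorphically isomorphic to the image of an idempotent $e$ of finite
order. It is the pull-back of the universal bundle by the map $\gamma$
that sends $x$ to the image of $e(x)$.

The matrix $\Lambda^re$ is an idempotent of rank one. Locally it equals
$v\otimes w$ with $v$ and $w$ holomorphic, where $v$ is a Pl\"ucker
vector of $\gamma$. Hence $u=\log\|\Lambda^re\|^2$, formed with the
Hilbert--Schmidt norm, is plurisubharmonic and satisfies
\[
0\le u\le(2+|x|)^C,\qquad\gamma^*\omega\le i\partial\bar\partial u .
\]
The Chern--Levine--Nirenberg inequality \cite{CLN} gives
\[
\int_{X\cap\BB(0,R)}(\gamma^*\omega)^j\wedge\beta^{d-j}=O(R^C),
\qquad 1\le j\le d .
\]
For $j=1$ this is (II).

Let $\Sigma$ be a Schubert variety of codimension $j\le d$. The average
of the integration currents of its unitary translates is a smooth
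invariant form, hence at most $C\omega^j$. For almost every translate,
the inverse image $Z$ under $\gamma$ has pure codimension $j$ or is
empty. By Fubini's theorem, the average of
$\int_Z(2+|x|)^{-C'}\beta^{d-j}$ is finite for large $C'$. So almost
every $Z$ has finite order. This is (III). \hfill$\square$

\end{document}
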